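\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ua}{U_{\mathrm{app}}}
\newcommand{\Us}{U_{\mathrm{sh}}}
\newcommand{\Up}{U_{\mathrm{pr}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Three-dimensional elastic wave equations]{On the rough solutions of 3D elastic wave equations: ill-posedness above $H^3$}
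\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cauchy problem of 3D isotropic nonlinear elasticity with displacement in $H^s$. The problem is known to be ill-posed for $s=3$, and the Smith--Tataru theorem for equations with one wave speed suggests well-posedness for every $s>3$. We show that this is false. Under two generic conditions on the third order elastic constants, norm inflation occurs for $3<s<\frac{5+\sqrt{57}}{4}=3.137\ldots$. For Hadamard (compressible neo-Hookean) materials we also prove local well-posedness for $s>\frac{19}{6}=3.166\ldots$, below the classical exponent $\frac72$.
\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{Overview}
The displacement $U:[0,T]\times\R^3\to\R^3$ of a homogeneous hyperelastic body satisfies
\begin{equation}\label{EW}
\partial_t^2U^i=\partial_k\Big(\frac{\partial W}{\partial F_{ik}}(F)\Big)=A^{kl}_{ij}(\nabla U)\,\partial_k\partial_lU^j,
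\end{equation}
with initial data
\begin{equation}\label{id}
(U,\partial_tU)|_{t=0}=(U_0,U_1).
\end{equation}
Here $F_{ik}=\delta_{ik}+\partial_kU^i$ is the deformation gradient, $W(F)$ is the stored energy, and $A^{kl}_{ij}=\partial^2W/\partial F_{ik}\partial F_{jl}$. An isotropic body carries fast pressure waves and slow shear waves. We ask: \textit{is \eqref{EW}--\eqref{id} well-posed in $H^s\times H^{s-1}$ for every $s>3$, as it would be if there were only one wave speed?}

We answer this question in the negative. For Hadamard materials we locate the true threshold in an interval of length less than $0.03$.

\subsection{Background}
Hughes, Kato and Marsden \cite{HKM} proved that \eqref{EW}--\eqref{id} is well-posed for $s>\frac72$. For the scalar equation
\begin{equation}\label{qw}
g^{\alpha\beta}(\phi)\partial_\alpha\partial_\beta\phi=q^{\alpha\beta}(\phi)\partial_\alpha\phi\,\partial_\beta\phi\quad\text{in }\R^{1+3},
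\end{equation}
in which $\phi$ plays the part of $\nabla U$, the same method requires $\phi\in H^r$ with $r>\frac52$. Strichartz estimates lower this exponent. Bahouri--Chemin \cite{BC} and Tataru \cite{T1} reached $r>\frac94$, Tataru \cite{T3} reached $r>\frac{13}6$, and Klainerman--Rodnianski \cite{KR} reached $r>2+\frac{2-\sqrt3}{2}$. Finally, Smith and Tataru \cite{ST} proved well-posedness for $r>2$, which is sharp by Lindblad's example \cite{L}. In terms of the displacement, this threshold is $s=3$. The last two improvements use the equation satisfied by the metric. For a general rough metric, the losses in Tataru's linear estimates do occur \cite{ST0}.

Less is known for systems with several speeds. For the compressible Euler equations, Disconzi--Luo--Mazzone--Speck \cite{DLMS}, Q.~Wang \cite{Wang} and Andersson--Zhang \cite{AZ,AZ2} reached the Smith--Tataru exponent for the sound waves, assuming extra regularity of the vorticity. Incompressible neo-Hookean materials were treated by Andersson and Kapitanski \cite{AK}.

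For compressible elasticity, An, Chen and Yin \cite{ACYin} proved ill-posedness in $H^3$, the analogue of Lindblad's result. An, Chen and Yu \cite{ACYu} proved well-posedness for admissible harmonic materials, with the divergence part in $H^{3+}$ and the curl part in $H^{4+}$. These two papers are the closest to ours. To our knowledge, neither well-posedness nor ill-posedness of \eqref{EW} in $H^s\times H^{s-1}$ was known for any $3<s<\frac72$.

\subsection{Motivation and contribution}
Our starting point is the method of \cite{AZ}. There the solution is split into a part that obeys the fast wave equation and a slower part. The terms that seem to lose a derivative are written as a time derivative plus a harmless remainder, and are absorbed into the unknown.

In elasticity the slower part is itself a wave, and we use the splitting in both directions. It yields estimates. It also shows that a shear wave acts as a freely chosen coefficient in the equation of the pressure wave. The new points are:

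(i) a free shear wave that forms a prescribed wave guide along a pressure ray;

(ii) a pulsating guide, and a guided mode whose self-interaction is the time derivative of a small term, although its effect on the central ray accumulates;

(iii) a stability theorem that needs only constant coefficient Strichartz estimates, and so applies to all isotropic materials;

(iv) a wave--wave system for Hadamard materials, which replaces the wave--transport system of \cite{LS,AZ}.

\subsection{Quantities and notations}
\begin{definition}\label{iso}
The material is \textit{isotropic} if $W$ is smooth near $I$ and $W(QFQ^{\mathrm T})=W(F)$ for all $Q\in O(3)$. The linearization of \eqref{EW} at $U=0$ is then
\[
LU:=\partial_t^2U-c_2^2\Delta U-(c_1^2-c_2^2)\nabla\dv U=0 ,
\]
and we always assume $c_1>c_2>0$. We set
\[
b_1=\frac{\partial^3W}{\partial F_{11}^3}(I),\qquad b_2=\frac{\partial^3W}{\partial F_{11}^2\partial F_{22}}(I).
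\]
\end{definition}

\begin{definition}\label{had}
A \textit{Hadamard material} \cite{John} has the stored energy
\[
W(F)=\tfrac12c_2^2|F|^2+h(\det F),\qquad h\in C^\infty(0,\infty),\quad h''>0 .
\]
It is isotropic, with $c_1^2=c_2^2+h''(1)$, $b_1=h'''(1)$ and $b_2=b_1+2h''(1)$.
\end{definition}

We rescale time so that $c_1=1$, and write $c=c_2<1$. We put $x=(x_1,y)$ with $y\in\R^2$, $\partial=(\partial_t,\nabla)$, $U[t]=(U(t),\partial_tU(t))$, and
\begin{gather*}
\|U[t]\|_s=\|U(t)\|_{H^s}+\|\partial_tU(t)\|_{H^{s-1}},\qquad K(t)=\|\nabla\partial U(t)\|_{L^\infty},\\
\cL_U=\partial_t^2-A^{kl}(\nabla U)\partial_k\partial_l,\qquad N(\nabla U)=A(\nabla U)-A(0).
\end{gather*}
The projections onto divergence free fields and onto gradients are $\PP$ and $\QQ$. The inhomogeneous Littlewood--Paley blocks are $\Delta_j$, and $S_j=\sum_{i<j}\Delta_i$. A \textit{smooth solution} is one in $C^\infty([0,T];H^\infty)$. Given a frequency $\Lambda\ge1$, we write
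\[
\|f\|_{(k)}=\sum_{j\le k}\Lambda^{-j}\|\nabla^jf\|_{L^2}.
\]

\subsection{Statement of results}
\begin{theorem}\label{ill}
Let the material be isotropic, with
\begin{equation}\label{gen}
b_1\neq0,\qquad b_1\neq b_2 .
\end{equation}
Let $3<s\le s'$ and $s<\frac52+\frac2{s'}$. For all $T>0$ and $\varepsilon>0$ there is a smooth solution of \eqref{EW} on $[0,T]$ such that
\[
\|\QQ U[0]\|_s+\|\PP U[0]\|_{s'}\le\varepsilon,\qquad \|\nabla U\|_{L^\infty_{t,x}}\le\varepsilon,\qquad \|U(T)\|_{H^s}\ge\varepsilon^{-1}.
\]
In particular, taking $s'=s$, the solution map is unbounded on every neighborhood of zero in $H^s\times H^{s-1}$ whenever
\[
3<s<s_*:=\frac{5+\sqrt{57}}4 .
\]
\end{theorem}

\begin{theorem}\label{well}
Consider a Hadamard material, and let $s>\frac{19}6$. For all $M_0,J_0>0$ there is $T>0$ with the following property. If
\begin{equation}\label{data}
\|U[0]\|_s\le M_0,\qquad \det(I+\nabla U_0)\ge J_0,
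\end{equation}
then \eqref{EW}--\eqref{id} has a solution on $[0,T]$ such that

$\mathrm{(1)}$ $U[\cdot]\in C([0,T];H^s\times H^{s-1})$, $\inf\det F>0$, and $\nabla\partial U\in L^2_tL^\infty_x$;

$\mathrm{(2)}$ $\|U[t]\|_s\le C(M_0,J_0)\|U[0]\|_s$;

$\mathrm{(3)}$ $U$ is unique in the class $\mathrm{(1)}$, and it depends continuously on the data in $C([0,T];H^s\times H^{s-1})$.
\end{theorem}

\begin{remark}
The first condition in \eqref{gen} is the genuine nonlinearity of pressure waves. The second says that their speed responds to a trace free strain. Both hold for Hadamard materials with $h'''(1)\ne0$. Both also hold for Saint Venant--Kirchhoff materials, where $b_1=3c_1^2$ and $b_2=c_1^2-2c_2^2$.
\end{remark}

\begin{remark}
For every $s'\in(3,4)$, Theorem \ref{ill} applies to some $s>3$. So, under \eqref{gen}, a theory with the divergence part in $H^{3+}$ needs the curl part in at least $H^4$. This is the extra derivative assumed in \cite{ACYu}, although we do not claim that the materials of that paper satisfy \eqref{gen}.
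\end{remark}

\begin{remark}
We do not determine the exact threshold. The range $s_*\le s\le\frac{19}6$ remains open for Hadamard materials, and for other materials we prove no well-posedness below $\frac72$.
\end{remark}

\subsection{A sketch of the proof}
As in the work of Bourgain and Li \cite{BL} on the incompressible Euler equations, norm inflation is obtained in two steps. We first find a small smooth solution in which the frequency along one ray grows by a large factor. We call this a blueshift. We then send a Gaussian beam \cite{Ral} of much higher frequency along that ray.

The hyperplane $z:=x_1-t=0$ is characteristic for pressure waves, but spacelike for shear waves. We can therefore prescribe the strain of a shear wave on it. The resulting conical wave is related to the X-waves of acoustics \cite{LG}. Near $z=0$ it changes the speed of pressure waves by an amount $V(t,y)$ of our choice. A pressure wave, measured by the change $\varphi$ that it makes in this speed, then obeys approximately
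\begin{equation}\label{KZ}
\partial_t\varphi+\tfrac12\Delta_y\partial_z^{-1}\varphi+(V+\varphi)\partial_z\varphi=0 .
\end{equation}
This is the Khokhlov--Zabolotskaya equation with a potential.

A potential $V\sim\Omega^2|y|^2$ confines a wave of frequency $\lambda$ to the tube $|y|\lesssim(\lambda\Omega)^{-1/2}$. This is the mechanism of the linear counterexample \cite{ST0}. Take $\Omega=\lambda^\sigma$ and $\partial_z\varphi\sim1$. Up to small losses, the pressure wave has $H^s$ norm $\lambda^{s-3-\sigma/2}$, and the shear wave has $H^{s'}$ norm $\lambda^{s'(1+\sigma)/2-2}$. Both are small for some $\sigma$ exactly when $s<\frac52+\frac2{s'}$.

Confinement alone gives no blueshift, because $\partial_z\varphi$ oscillates along the ray at frequency $\Omega$. We let the guide pulsate in resonance with this oscillation. In general the term $\varphi\partial_z\varphi$ then becomes resonant too. For the first radially excited mode it does not, because the Laguerre polynomials satisfy
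\[
L_1(x)^2=\tfrac12L_0(2x)+\tfrac12L_2(2x),
\]
with no $L_1(2x)$ term on the right. The wave stays linear, while the frequency along the central ray grows exponentially.

For Theorem \ref{well}, we take a divergence and a curl adapted to $F$. They satisfy scalar wave equations with sources of the form $\partial_tG+B$. After absorbing $G$, we apply Tataru's estimates.

\subsection{Outline of the paper}
Section 2 collects the formulations and the known estimates. Section 3 contains the energy estimates and the stability theorem. Sections 4 and 5 reduce Theorems \ref{well} and \ref{ill} to Propositions \ref{smooth} and \ref{blue}. We prove Proposition \ref{blue} in Sections 6 and 7, and Proposition \ref{smooth} in Section 8.

\section{Preliminaries: formulations, commutator and Strichartz estimates}

\subsection{Some formulations of \eqref{EW}}
\begin{lemma}\label{coef}
For an isotropic material, the linear part of $N^{11}_{11}(\nabla U)$ is
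\[
b_1\partial_1U^1+b_2(\partial_2U^2+\partial_3U^3).
\]
For $i=2,3$, the linear part of $N^{11}_{i1}(\nabla U)$ is a combination of $\partial_iU^1$ and $\partial_1U^i$.
\end{lemma}
\begin{proof}
By invariance under coordinate reflections, a third derivative of $W$ at $I$ vanishes unless each of $1,2,3$ occurs an even number of times among its six indices. Exchanging $x_2$ and $x_3$ shows that $\partial_2U^2$ and $\partial_3U^3$ have the same coefficient.
\end{proof}

For a Hadamard material, put $E_i^k=\sqrt{h''(\det F)}\,(\cof F)_{ik}$. The derivative $\partial^2\det F/\partial F_{ik}\partial F_{jl}$ is antisymmetric in $k,l$. Hence
\begin{equation}\label{hadeq}
(\cL_Uw)^i=\square w^i-E_i^kE_j^l\partial_k\partial_lw^j,\qquad\square=\partial_t^2-c^2\Delta .
\end{equation}
We define
\[
X_i=E_i^k\partial_k,\quad D=X_jw^j,\quad \omega_{ij}=X_iw^j-X_jw^i,\quad g^{kl}=c^2\delta^{kl}+E_i^kE_i^l .
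\]

\begin{lemma}\label{ww}
Let $F$ take values in a compact subset of $\{\det F>0\}$, and let $\cL_Uw=f$. Then $\partial_t^2D-\partial_k(g^{kl}\partial_lD)$ and $\square\omega_{ij}$ both have the form $\partial_tG+\dv G'+G''$, where
\[
|G|+|G'|\lesssim K|\nabla w|+|f|,\qquad |G''|\lesssim K\big(|\nabla\partial w|+K|\nabla w|+|f|\big).
\]
Moreover $\partial_tD-G$, respectively $\partial_t\omega_{ij}-G$, is $O(|\nabla\partial_tw|)$.
\end{lemma}
\begin{proof}
We have $|\partial E|\lesssim K$. By \eqref{hadeq}, $\square w^j=X_jD+\tilde f^j$ with $\tilde f=f+O(K|\nabla w|)$. The Leibniz rule gives
\begin{align*}
\square(X_iw^j)={}&X_iX_jD+X_i\tilde f^j+\partial_t(\partial_tE_i^k\,\partial_kw^j)\\
&-c^2\partial_l(\partial_lE_i^k\,\partial_kw^j)+O(K|\nabla\partial w|).
\end{align*}
Write $X_i\tilde f=\partial_k(E_i^k\tilde f)+O(K|\tilde f|)$, and take the trace and the antisymmetric part in $i,j$. It remains to note that
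\[
X_iX_iD=\partial_k(E_i^kE_i^l\partial_lD)+O(K|\nabla D|),\qquad [X_i,X_j]D=O(K|\nabla D|),
\]
and that $|\nabla D|\lesssim|\nabla^2w|+K|\nabla w|$.
\end{proof}

\subsection{Classical commutator and Strichartz estimates}
We use the standard Moser estimates for products, compositions and commutators with $\nabla^j$; see \cite{BCD,M}. We also use the classical local theory \cite{HKM}. Data in $H^\infty$, with $F$ in a compact set on which $A$ is strongly elliptic, give a unique smooth solution. This solution continues as long as $F$ stays in such a set and the Sobolev norms stay bounded.

\begin{lemma}\label{comm}
For $r>0$,
\[
\big\|2^{jr}\|[\Delta_j,\phi]\nabla f\|_{L^2}\big\|_{\ell^2_j}\lesssim\|\nabla\phi\|_{L^\infty}\|f\|_{H^r}+\|f\|_{L^\infty}\|\nabla\phi\|_{H^r}.
\]
\end{lemma}
\begin{proof}
An integration by parts in the kernel gives $\|[\Delta_j,\phi]\nabla f\|_{L^2}\lesssim\|\nabla\phi\|_{L^\infty}\|f\|_{L^2}$. This suffices for bounded $j$. For large $j$ we apply it to $S_{j-5}\phi$, for which only the frequencies $\simeq2^j$ of $f$ contribute. For $\phi'=\phi-S_{j-5}\phi$ we write $\phi'\nabla f=\nabla(\phi'f)-f\nabla\phi'$. Both terms of the commutator are then bounded by $\|f\|_{L^\infty}\|\nabla\phi'\|_{L^2}$, which can be summed because $r>0$.
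\end{proof}

\begin{lemma}[Tataru {\cite[Theorem 1.1]{T3}}]\label{tat}
Let $|I|\le1$. Let $g^{kl}$ be symmetric, bounded and uniformly positive on $I\times\R^3$, with
\[
\|\partial g\|_{L^1_tL^\infty_x}+|I|\,\|\partial^2g\|_{L^1_tL^\infty_x}\lesssim1 .
\]
If $2<p<\infty$ and $\frac1p+\frac1q=\frac12$, then
\[
\||\nabla|^{1-\frac2p}u\|_{L^p_tL^q_x}\lesssim\|\partial u\|_{L^\infty_tL^2_x}+\|(\partial_t^2-g^{kl}\partial_k\partial_l)u\|_{L^1_tL^2_x}.
\]
\end{lemma}

The operator $L$ acts on $\PP u$ and on $\QQ u$ as a flat wave operator. The usual Strichartz estimates, with $p$ close to $2$, and the Sobolev embedding give, for $|I|\le1$ and $\delta>0$,
\begin{equation}\label{flat}
\|\partial u\|_{L^2(I;L^\infty)}\lesssim\|\partial u\|_{L^\infty(I;H^{1+\delta})}+\|Lu\|_{L^1(I;H^{1+\delta})}.
\end{equation}

\section{Basic energy estimates and stability theorem}
By Plancherel's theorem, there is $\epsilon_0>0$ such that
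\[
\int A^{kl}(\nabla U)\partial_lw\cdot\partial_kw\,dx\simeq\|\nabla w\|_{L^2}^2\quad\text{if }|\nabla U|\le\epsilon_0 .
\]
In that case we let $\mathbf E(w)$ be this integral plus $\|\partial_tw\|_{L^2}^2$. For a Hadamard material, with $F$ in a compact subset of $\{\det F>0\}$, we use instead $\mathbf E(w)=\int(|\partial_tw|^2+c^2|\nabla w|^2+D^2)\,dx$. In both cases $\mathbf E(w)\simeq\|\partial w\|_{L^2}^2$, and integration by parts gives
\begin{equation}\label{en}
\frac d{dt}\mathbf E(w)\lesssim K\,\mathbf E(w)+\|\cL_Uw\|_{L^2}\,\mathbf E(w)^{1/2}.
\end{equation}

\begin{theorem}[Energy estimates]\label{energy}
In either case above, let $U,U'$ be smooth solutions, and let $K'$ be the function $K$ of $U'$. For $s>2$ and $0\le t\le1$,
\begin{gather}
\big\|2^{j(s-2)}\|\cL_U\Delta_j\partial U\|_{L^2}\big\|_{\ell^2_j}\lesssim K\|\partial U\|_{H^{s-1}},\label{para}\\
\|U[t]\|_s+\|\partial_t^2U(t)\|_{H^{s-2}}\lesssim e^{C\int_0^tK}\|U[0]\|_s,\label{high}\\
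\|(U-U')[t]\|_1\lesssim e^{C\int_0^t(K+K')}\|(U-U')[0]\|_1 .\label{diff}
\end{gather}
\end{theorem}
\begin{proof}
Differentiating the divergence form of \eqref{EW} gives $\cL_U\partial U=(\partial_kA^{kl})\partial_l\partial U$. So \eqref{para} follows from Lemma \ref{comm} and the Moser estimates. The divergence form also gives $\|\partial_t^2U\|_{H^{s-2}}\lesssim\|\nabla U\|_{H^{s-1}}$. For \eqref{high}, apply \eqref{en} and Gronwall's inequality to
\[
\mathbf E(U)+\sum_j2^{2j(s-2)}\mathbf E(\Delta_j\partial U)\simeq\|\partial U\|_{H^{s-1}}^2 .
\]
For \eqref{diff}, use \eqref{en} and $\cL_U(U-U')=(A(\nabla U)-A(\nabla U'))\nabla^2U'$. The undifferentiated $L^2$ norms are recovered by integrating in time.
\end{proof}

\begin{theorem}[Stability theorem]\label{stab}
Let the material be isotropic and $0<\delta<1$. Consider functions $\Ua\in C^\infty([0,1];H^\infty)$, data $U[0]\in H^\infty$ and numbers $\varrho>0$, all depending on a parameter $\Lambda\to\infty$. Put
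\[
f=\cL_{\Ua}\Ua,\qquad R=U-\Ua,\qquad \Theta=1+\Lambda\|\nabla\Ua\|_{L^\infty_{t,x}} .
\]
Assume that $|\nabla\Ua|\le\epsilon_0/2$, that $\Lambda^{2+\delta}\Theta^{1/2}\varrho\to0$, and that for each $k\ge0$
\[
\|\nabla^{k+1}\partial\Ua\|_{L^\infty_{t,x}}\lesssim\Lambda^k,\qquad \|\partial R(0)\|_{(k)}+\int_0^1\|f\|_{(k)}\,dt\lesssim\varrho .
\]
Then, for large $\Lambda$, the smooth solution $U$ exists on $[0,1]$, and for each $k\ge0$
\begin{gather}
\sup_t\|\partial R\|_{(k)}\lesssim\varrho,\qquad \|\nabla^k\partial R\|_{L^\infty_{t,x}}\lesssim\Lambda^{k+\frac32}\varrho,\label{st1}\\
\|\nabla^k\partial R\|_{L^2_tL^\infty_x}\lesssim\Lambda^{k+1+\delta}\Theta^{1/2}\varrho .\label{st2}
\end{gather}
\end{theorem}
\begin{proof}
We work on an interval $[0,t_1]$ on which
\begin{equation}\label{boot}
|\nabla R|\le\epsilon_0/2,\qquad\int_0^{t_1}\big(\Lambda\|\nabla R\|_{L^\infty}+\|\nabla\partial R\|_{L^\infty}\big)dt\le1 .
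\end{equation}
With $\tilde A=A(\nabla U)-A(\nabla\Ua)$, we have
\[
\cL_UR=\tilde A\,\nabla^2\Ua-f .
\]
In the variable $\Lambda x$, all derivatives of $\nabla\Ua$ and $\nabla^2\Ua$ are bounded. So the Moser estimates give
\[
\|\tilde A\|_{(k)}+\|\tilde A\,\nabla^2\Ua\|_{(k)}\lesssim\|\nabla R\|_{(k)} .
\]
We also have $\|\nabla\tilde A\|_{L^\infty}\lesssim1+\|\nabla^2R\|_{L^\infty}$, and $|\nabla^iA(\nabla\Ua)|\lesssim\Lambda^{i-1}$ for $i\ge1$. We use the Leibniz rule for $A(\nabla\Ua)$ and the Moser commutator estimate for $\tilde A$. This gives
\begin{equation}\label{cm}
\Lambda^{-j}\|[\nabla^j,A(\nabla U)]\nabla^2R\|_{L^2}\lesssim(1+\|\nabla^2R\|_{L^\infty})\|\nabla R\|_{(j)} .
\end{equation}
Now \eqref{en}, \eqref{boot} and Gronwall's inequality prove the first bound in \eqref{st1}. The second is the rescaled Sobolev embedding.

Next, $LR=N(\nabla U)\nabla^2R+\cL_UR$. By \eqref{cm},
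\[
\|N(\nabla U)\nabla^2R\|_{(k)}\lesssim\big(\Lambda\|\nabla U\|_{L^\infty}+1+\|\nabla^2R\|_{L^\infty}\big)\|\nabla R\|_{(k+1)} .
\]
Hence $\int_0^{t_1}\|LR\|_{(k)}\,dt\lesssim\Theta\varrho$ for every $k$. Following \cite{BC,T3}, we split $[0,t_1]$ into at most $2\Theta$ intervals $I$ with $\int_I\|LR\|_{(k+2)}\,dt\lesssim\varrho$. On each of them, \eqref{flat} and \eqref{st1} give
\[
\|\nabla^k\partial R\|_{L^2(I;L^\infty)}\lesssim\Lambda^{k+1+\delta}\varrho .
\]
Summing the squares proves \eqref{st2}. For large $\Lambda$, the bounds \eqref{st1} and \eqref{st2} strictly improve \eqref{boot}. By continuity we may take $t_1=1$.
\end{proof}

\section{Reduction to the case of smooth initial data}
Theorem \ref{well} follows from the next statement, which is proved in Section 8.

\begin{proposition}\label{smooth}
Consider a Hadamard material and $s>\frac{19}6$. There is $T=T(M_0,J_0)\in(0,1]$ such that all $H^\infty$ data satisfying \eqref{data} give a smooth solution on $[0,T]$ with
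\[
\|K\|_{L^2(0,T)}\le1,\qquad \det F\ge J_0/2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{well} by Proposition \ref{smooth}]
We use frequency envelopes, as in \cite{IT}. For $j\ge j_0(M_0,J_0)$, the data $S_jU[0]$ satisfy \eqref{data} with $CM_0$ and $J_0/2$. Let $U_{(j)}$ be the corresponding solutions, which live on a common interval. Put
\[
d_j=\sum_i2^{-|i-j|/2}\|\Delta_iU[0]\|_s,\qquad (d_j)\in\ell^2 .
\]
By \eqref{high} and \eqref{diff},
\[
\|U_{(j)}[t]\|_{s+1}\lesssim2^jd_j,\qquad\|(U_{(j+1)}-U_{(j)})[t]\|_1\lesssim2^{-(s-1)j}d_j .
\]
Thus $\|\Delta_i(U_{(j+1)}-U_{(j)})[t]\|_s\lesssim2^{-|i-j|}d_j$. It follows that $U_{(j)}$ converges to a solution $U$, with
\begin{equation}\label{tail}
\sup_t\|(U-U_{(j)})[t]\|_s\lesssim\Big(\sum_{i\ge j}d_i^2\Big)^{1/2}.
\end{equation}
The bound \eqref{high} and the bounds on $K$ and $\det F$ pass to the limit. This proves (1) and (2).

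The proof of \eqref{diff} is valid in the class (1), which gives uniqueness. For fixed $j$, the map $U[0]\mapsto U_{(j)}$ is continuous into $C([0,T];H^s\times H^{s-1})$, by interpolation between \eqref{diff} and \eqref{high} at the level $s+1$. The right side of \eqref{tail} tends to zero uniformly on compact sets of data. This proves (3).
\end{proof}

\section{Reduction to a blueshift along one ray}
In Sections 5--7 we assume the hypotheses of Theorem \ref{ill}. We call $U$ \textit{axisymmetric} if $U(t,Qx)=QU(t,x)$ for every $Q\in O(3)$ fixing $e_1$. By uniqueness, \eqref{EW} preserves this property. For such a solution, the matrix $A^{11}(\nabla U)$ is diagonal on the axis $y=0$. Pressure waves travel along the axis with the speed
\[
v(t,x_1)=\big(A^{11}_{11}(\nabla U(t,x_1,0))\big)^{1/2}.
\]
The \textit{central ray} and its \textit{blueshift} $B$ are defined by
\[
\dot x_1(t)=v(t,x_1(t)),\quad x_1(0)=0,\qquad B=\exp\Big(-\int_0^1\partial_1v(t,x_1(t))\,dt\Big).
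\]

\begin{proposition}\label{blue}
For each $M>0$ there is a family of smooth axisymmetric solutions on $[0,1]$, depending on $\lambda\to\infty$, such that
\[
\|\QQ U[0]\|_s+\|\PP U[0]\|_{s'}+\|\nabla U\|_{L^\infty_{t,x}}\to0,\qquad B\to e^M .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ill} by Proposition \ref{blue}]
The scaling $U\mapsto TU(t/T,x/T)$ changes the norms by factors that depend only on $T$. So we may take $T=1$. Fix a solution $U$ from Proposition \ref{blue} with $\lambda$ large, so that $\frac12\le v\le2$. We perturb it at a frequency $\Lambda\to\infty$. The linearized operator is
\[
\cL'u=\partial_t^2u-\partial_k(A^{kl}(\nabla U)\partial_lu).
\]

\textbf{Step 1: the phase.}
Since $\nabla U$ is small, the largest eigenvalue $H(t,x,\xi)^2$ of $A(\xi):=A^{kl}\xi_k\xi_l$ is simple. The positive root $H$ is smooth, and it extends holomorphically in $\xi$ near the positive $\xi_1$ axis. The same holds for the eigenvector $e(t,x,\xi)$ with first component $1$. Write $\xi=(\xi_1,\eta)$. By axisymmetry,
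\[
H=v\xi_1+\tfrac12\big(H_1|y|^2+2H_2\,y\cdot\eta+H_3\,\eta\cdot\eta\big)+O(|y|^3+|\eta|^3),
\]
with real coefficients $H_i(t,x_1,\xi_1)$. We solve
\begin{align*}
&(\partial_t+v\partial_1)S_0=0,&&S_0|_{t=0}=x_1,\\
&(\partial_t+v\partial_1)\Gamma+H_1+2H_2\Gamma+H_3\Gamma^2=0,&&\Gamma|_{t=0}=i,
\end{align*}
where the $H_i$ are evaluated at $\xi_1=\partial_1S_0>0$. Note that $\partial_1S_0(1,x_1(1))=B$.

Along a ray, $\Gamma=P/Y$, where $\dot Y=H_2Y+H_3P$, $\dot P=-H_1Y-H_2P$ and $(Y,P)(0)=(1,i)$. This system conserves $\im(P\bar Y)=1$. Hence $\Gamma$ exists on $[0,1]$ and $\im\Gamma>0$. The phase $S=S_0+\frac12\Gamma|y|^2$ satisfies
\[
\partial_tS+H(t,x,\nabla S)=O(|y|^3).
\]

\textbf{Step 2: the beam.}
For a vector amplitude $\mathfrak a$,
\[
\cL'(\mathfrak ae^{i\Lambda S})=e^{i\Lambda S}\big(\Lambda^2(A(\nabla S)-S_t^2)\mathfrak a+i\Lambda\mathcal T\mathfrak a+\cL'\mathfrak a\big),
\]
where $\mathcal T=2S_t\partial_t-(A^{kl}+A^{lk})\partial_kS\,\partial_l$ up to terms of order zero. Take $\mathfrak a_0=\alpha(t,x_1)\,e(t,x,\nabla S)$. On the axis, the first component of $\mathcal T\mathfrak a_0$ is $2S_t(\partial_t+v\partial_1)\alpha$ plus a multiple of $\alpha$. We choose $\alpha\not\equiv0$ so that this component vanishes. We take $\alpha(0,\cdot)$ supported so close to $0$ that
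\[
B/2\le\partial_1S_0(1,\cdot)\le2B\quad\text{on the support of }\alpha(1,\cdot).
\]
On the axis, $A(\nabla S)-S_t^2$ is diagonal and its kernel is $\mathbb Ce_1$. So there is $\mathfrak a_1(t,x_1)$ with $(A(\nabla S)-S_t^2)\mathfrak a_1+i\mathcal T\mathfrak a_0=0$ there. With a cutoff $\phi(y)$ of small support, equal to $1$ near $0$, put
\[
u=\Lambda^{1/2}\phi(y)(\mathfrak a_0+\Lambda^{-1}\mathfrak a_1)e^{i\Lambda S}.
\]
We normalize $\alpha$ so that $\|u(0)\|_{L^2}\to1$. We have
\[
\cL'u=\Lambda^{1/2}e^{i\Lambda S}\,O(\Lambda^2|y|^3+\Lambda|y|+1).
\]
Each factor $|y|$ gains $\Lambda^{-1/2}$, and each derivative costs at most $\Lambda$. Therefore
\begin{equation}\label{gb}
\|\cL'u\|_{(k)}\lesssim\Lambda^{\frac12},\qquad\|\partial^ku\|_{L^2}\lesssim\Lambda^k,\qquad\|\partial^ku\|_{L^\infty}\lesssim\Lambda^{k+\frac12}.
\end{equation}

Both $u(0)$ and $\Lambda^{-1}\partial_tu(0)$ have the form $\Lambda^{1/2}(\beta e_1+O(|y|+\Lambda^{-1}))e^{i\Lambda S}$, with a scalar $\beta\in C_c^\infty$. At $t=0$ we have $\nabla S=e_1+O(|y|)$. So such a field differs from the gradient $\nabla(-i\Lambda^{-1/2}\beta e^{i\Lambda S})$ by $O(\Lambda^{-1/2})$ in each norm $\|\cdot\|_{(k)}$. Thus
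\begin{equation}\label{gbP}
\Lambda\|\PP u(0)\|_{(k)}+\|\PP\partial_tu(0)\|_{(k)}\lesssim\Lambda^{1/2}.
\end{equation}

\textbf{Step 3: growth.}
In this step $\Lambda$ is large, and the constants in $\lesssim$ and $\simeq$ depend only on $s$. We have
\begin{gather*}
\frac d{dt}\im\int\bar u\cdot\partial_tu=\im\int\bar u\cdot\cL'u=O(\Lambda^{1/2}),\\
\im\int\bar u\cdot\partial_tu=-\Lambda\int v\,\partial_1S_0\,|u|^2+O(1).
\end{gather*}
Hence $\|u(1)\|_{L^2}\simeq B^{-1/2}$. Also $\|\nabla u(1)\|_{L^2}\simeq\Lambda B\|u(1)\|_{L^2}$. By interpolation,
\begin{equation}\label{grow}
\|u(1)\|_{H^s}\gtrsim\Lambda^sB^{s-\frac12},\qquad\text{while}\qquad\|u[0]\|_s\lesssim\Lambda^s .
\end{equation}
Let $w$ be one of the four fields $\pm B^{-1}\Lambda^{-s}\re u$, $\pm B^{-1}\Lambda^{-s}\im u$. By \eqref{grow} we can choose it so that $\|U(1)+w(1)\|_{H^s}\gtrsim B^{s-3/2}$.

\textbf{Step 4: the nonlinear solution.}
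We apply Theorem \ref{stab} to $\Ua=U+w$, with the data $U[0]+\QQ w[0]$. By \eqref{gb}, the part of $f$ that is linear in $w$ is $O(\Lambda^{1/2-s})$ in each norm $\|\cdot\|_{(k)}$. The rest is $O(\Lambda^{3/2-s}\Lambda^{2-s})$, which is smaller since $s>3$. In view of \eqref{gbP}, we can take $\varrho=\Lambda^{1/2-s}$. Since $\Theta\lesssim\Lambda$, we have $\Lambda^{2+\delta}\Theta^{1/2}\varrho\to0$ for $\delta<s-3$.

We obtain a smooth solution $\tilde U=U+w+R$ with
\[
\|R(1)\|_{H^s}\lesssim\Lambda^{s-1}\varrho\to0,\qquad \|\nabla(w+R)\|_{L^\infty_{t,x}}\to0 .
\]
Its data satisfy $\PP\tilde U[0]=\PP U[0]$ and $\|\QQ(\tilde U-U)[0]\|_s\le C(s)B^{-1}$. Choosing first $M$, then $\lambda$, and then $\Lambda$ large proves the theorem.
\end{proof}

\section{A wave guide made of shear waves}

\subsection{The parameters}
The assumptions on $s$ and $s'$ allow us to fix $\sigma$ with
\[
2(s-3)<\sigma<\frac4{s'}-1 .
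\]
Then $0<\sigma<\frac13$. Put $\gamma=\frac{1-3\sigma}2>0$, and fix $\delta>0$ so small that
\begin{equation}\label{del}
30\delta<\min(\sigma,\gamma),\qquad s-3-\tfrac\sigma2+5\delta<0,\qquad \tfrac{s'(1+\sigma)}2-2+2\delta<0 .
\end{equation}
For large $\lambda$ we define
\[
\Omega=\lambda^\sigma,\quad\vartheta=(\Omega/\lambda)^{1/2},\quad\mu=\lambda^{1-\delta}\vartheta,\quad a=\Omega^2\mu^{-2}=\lambda^{2\delta}\vartheta^2,\quad\kappa=\lambda^{-10\delta}.
\]
The shear wave will have frequency $\mu$ and strain $a$. Note that $\Omega\le\mu\le\lambda$, $a\ge\lambda^{-1}$ and $\lambda\vartheta^3=\lambda^{-\gamma}$. We compute
\begin{gather*}
a\mu=\lambda^{\delta-\gamma},\qquad\lambda a\vartheta=\lambda^{2\delta-\gamma},\qquad \lambda a\Omega/\mu=\lambda^{3\delta-\gamma},\\
\lambda a^2\mu^{\frac12+2\delta}\le\lambda^{6\delta-\frac32\gamma}.
\end{gather*}
Consequently
\begin{equation}\label{small}
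\max\Big\{\frac{a\mu}\kappa,\ \lambda a\vartheta,\ \frac{\lambda a\Omega}\mu,\ \lambda a^2\mu^{\frac12+2\delta},\ \vartheta,\ \frac1\Omega\Big\}\le\kappa .
\end{equation}
Implicit constants may depend on $M,\sigma,\delta$, but not on $\lambda$.

Define $\theta(\tau)$, $r(\tau)$ and $q(\tau)$ by
\begin{equation}\label{rq}
r=1+\tfrac12\cos3\theta,\qquad\theta'=r^{-2},\quad\theta(0)=0,\qquad r''+qr=r^{-3}.
\end{equation}
The functions $r$, $q$ and $e^{i\theta}$ are smooth and periodic in $\tau$.

Fix an integer $n_0\ge1/\delta$. Choose a real radial function $V_0$ on $\R^2$ with
\[
\widehat V_0\in C_c^\infty(\{1<|\eta|<2\}),\qquad V_0(y)=\tfrac12|y|^2+O(|y|^{n_0}).
\]
This is possible because the second condition prescribes only finitely many radial moments of $\widehat V_0$. Let $\phi_0\in C_c^\infty(\R)$ equal $1$ on $[0,1]$, and set
\[
V(t,y)=a\,q_0(t)V_0(\mu y),\qquad q_0(t)=\phi_0(t)\,q(\Omega t).
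\]
Expanding $q$ in a Fourier series, we see that
\begin{equation}\label{qhat}
\|\langle\nu/\Omega\rangle^k\,\widehat q_0(\nu)\|_{L^1\cap L^2}\lesssim1\quad\text{for every }k .
\end{equation}

\subsection{The linear shear wave}
Recall that $z=x_1-t$.

\begin{lemma}\label{shear}
There is a real, smooth, axisymmetric solution of $L\Us=0$, $\dv\Us=0$, such that for all $t$ and $k\ge0$
\begin{equation}\label{sh1}
\begin{gathered}
\|\partial^k\Us\|_{L^\infty}\lesssim a\mu^{k-1},\qquad\|\partial^k\Us\|_{L^2}\lesssim a\mu^{k-2},\\
\|\partial^k\Us\|_{L^4}\lesssim a\mu^{k-\frac74+\frac\delta2}.
\end{gathered}
\end{equation}
On the hyperplane $z=0$ it satisfies
\begin{equation}\label{sh2}
\Us^1=0,\qquad(b_1-b_2)\,\partial_1\Us^1=2V,\qquad|\partial_1\Us^2|+|\partial_1\Us^3|\lesssim a\Omega/\mu .
\end{equation}
\end{lemma}
\begin{proof}
The plane wave $e^{i(\nu t+\xi z+\eta\cdot y)}$ solves the wave equation of speed $c$ when $(\nu-\xi)^2=c^2(\xi^2+|\eta|^2)$. Since $c<1$, the roots
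\[
\xi_\pm(\nu,|\eta|)=\frac{\nu\pm c\sqrt{\nu^2+(1-c^2)|\eta|^2}}{1-c^2}
\]
are real. Write $V=\iint\widehat V e^{i(\nu t+\eta\cdot y)}d\nu\,d\eta$, and define
\begin{gather*}
\psi=\iint\widehat V(\nu,\eta)\,e^{i(\nu t+\eta\cdot y)}\,\frac{e^{i\xi_+z}-e^{i\xi_-z}}{i(\xi_+-\xi_-)|\eta|^2}\,d\nu\,d\eta,\\
\Us=\frac2{b_1-b_2}\big(-\Delta_y\psi,\ \nabla_y\partial_1\psi\big).
\end{gather*}
This field is real, axisymmetric and divergence free, and it solves $L\Us=0$. On $z=0$ we have $\psi=0$ and $-\Delta_y\partial_1\psi=V$. There, $\partial_1^2\psi$ has the multiplier
\[
\frac{i(\xi_++\xi_-)}{|\eta|^2}=\frac{2i\nu}{(1-c^2)|\eta|^2}.
\]
With \eqref{qhat}, this proves \eqref{sh2}.

On the support of $\widehat V$ we have $|\eta|\simeq\mu$ and $|\xi_\pm|\lesssim\xi_+-\xi_-\simeq\mu+|\nu|$. So the multiplier of $\partial^k\Us$ is $O(\mu^{k-1}\langle\nu/\mu\rangle^k)$. The $L^\infty$ bound follows from \eqref{qhat}. Since $\partial_\nu\xi_\pm\simeq1$, the $L^2$ bound follows from Plancherel's theorem.

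For the $L^4$ bound, put $\bar\nu=\nu/\mu$. Each component of $\partial^k\Us$ is a finite sum of terms
\begin{gather*}
a\mu^{k-1}\int\widehat q_0(\nu)e^{i\nu t}I_\nu(\mu z,\mu y)\,d\nu,\\
I_\nu(z,y)=\int_1^2e^{iz\xi_\pm(\bar\nu,\rho)}\,\partial_y^\beta\big(J_0(\rho|y|)\big)\,m(\bar\nu,\rho)\,d\rho ,
\end{gather*}
where $|m|\lesssim\langle\bar\nu\rangle^k$ and $J_0$ denotes the Bessel function. We have $|\partial_y^\beta J_0(\rho|y|)|\lesssim\langle y\rangle^{-1/2}$. The map $\rho\mapsto\xi_\pm(\bar\nu,\rho)$ is monotone, with $|\partial_\rho\xi_\pm|\gtrsim\langle\bar\nu\rangle^{-1}$. The triangle inequality and Plancherel's theorem in $z$ give
\[
\|I_\nu(\cdot,y)\|_{L^\infty_z\cap L^2_z}\lesssim\langle\bar\nu\rangle^{k+1}\langle y\rangle^{-1/2}.
\]
Thus $\|I_\nu\|_{L^p(\R^3)}\lesssim\langle\bar\nu\rangle^{k+1}$ for each $p>4$. By \eqref{qhat}, $\|\partial^k\Us\|_{L^p}\lesssim a\mu^{k-1-3/p}$. We interpolate this with the $L^2$ bound, taking $p$ close to $4$.
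\end{proof}

\subsection{The nonlinear shear wave}
\begin{lemma}\label{back}
For large $\lambda$, the solution $\bar U=\Us+\bar R$ of \eqref{EW} with data $\Us[0]$ is smooth on $[0,1]$. For all $k\ge0$,
\[
\|\nabla^k\partial\bar U\|_{L^\infty_{t,x}}\lesssim a\mu^k,\qquad\|\nabla^k\partial\bar R\|_{L^2_tL^\infty_x}\lesssim\mu^k\lambda^{-1}\kappa .
\]
\end{lemma}
\begin{proof}
We use Theorem \ref{stab} with $\Lambda=\mu$ and $\Ua=\Us$. Here $\Theta\lesssim1$ and $f=-N(\nabla\Us)\nabla^2\Us$. Every term of $\nabla^kf$ has at least two factors that are derivatives of $\Us$. We put two of them in $L^4$. By \eqref{sh1} we can take $\varrho=a^2\mu^{-\frac12+\delta}$, and $\mu^{2+\delta}\varrho\le(a\mu)^2\to0$. The conclusions follow from \eqref{st1} and \eqref{st2}, since $\mu^{3/2}\varrho\le a$ and, by \eqref{small}, $\mu^{1+\delta}\varrho\le\kappa/\lambda$.
\end{proof}

\section{The guided pressure wave: proof of Proposition \ref{blue}}
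We use the variables
\[
\tau=\Omega t,\qquad Z=\lambda z,\qquad Y=\lambda\vartheta y .
\]
Let $\cS$ be the class of functions of $(\tau,Z,Y)$, depending on $\lambda$, for which the function and each of its derivatives is $O(\langle\kappa Z\rangle^{-n}\langle Y\rangle^{-n})$ for every $n$, uniformly in $\lambda$ and $\tau$. As a function of $x$, and with $\Lambda=\lambda$, each $f\in\cS$ satisfies
\begin{equation}\label{vol}
\|f\|_{(k)}\lesssim(\lambda\kappa)^{-\frac12}(\lambda\vartheta)^{-1}=\lambda^{-1}(\kappa\Omega)^{-\frac12}.
\end{equation}

\subsection{The profile}
For $\varphi=\lambda^{-1}\chi$ and the potential $\frac12\Omega^2q|y|^2$, equation \eqref{KZ} becomes $\Omega\cP\chi+\chi\partial_Z\chi=0$, where
\[
\cP=\partial_\tau+\tfrac12\Delta_Y\partial_Z^{-1}+\tfrac12q(\tau)|Y|^2\partial_Z .
\]
The effect of the pulsation is described by the integrals
\[
G_k(\tau)=\int_0^\tau r^{-1}e^{-ik\theta}\,d\tau'=\int_0^{\theta(\tau)}\big(1+\tfrac12\cos3\theta\big)e^{-ik\theta}\,d\theta .
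\]
When $\theta$ increases by $2\pi$, the variable $\tau$ increases by $\frac98\cdot2\pi$ and $G_3$ increases by $\frac14\cdot2\pi$. The functions $G_1$ and $G_5$ return to their values. Hence
\begin{equation}\label{G}
G_1,\quad G_5\quad\text{and}\quad G_3-\tfrac29\tau\quad\text{are smooth and periodic.}
\end{equation}

\begin{lemma}\label{prof}
Let $m\in\mathbb C$. There is a real function $\chi$, radial in $Y$, whose frequencies in $Z$ satisfy $\frac12\le|\xi|\le3$, such that $\partial_Z^{-2}\chi\in\cS$ and
\begin{equation}\label{pr1}
\Omega\cP\chi+\chi\partial_Z\chi\in\kappa\cS .
\end{equation}
For $|Z|\le1$ and $j=0,1$,
\begin{equation}\label{pr2}
\partial_Z^j\chi(\tau,Z,0)=2\re\big(i^jm\,G_3'(\tau)e^{iZ}\big)+O(\kappa).
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1: linear modes.}
We use the classical Laguerre--Gauss beams \cite{KL}. Let $L_0=1$, $L_1=1-x$ and $L_2=1-2x+\frac12x^2$. For $\xi>0$ put
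\[
e_n(\xi)=r^{-1}e^{-i(2n+1)\theta}L_n(\xi\rho)\,e^{i\xi(Z+\frac12\Gamma|Y|^2)},\qquad\rho=\frac{|Y|^2}{r^2},\quad\Gamma=\frac{r'}r+\frac i{r^2}.
\]
By \eqref{rq}, $\Gamma'+\Gamma^2+q=0$. So $\cP$ acts on the factor in front of the last exponential as
\[
\partial_\tau+\Gamma\,Y\cdot\nabla_Y+\Gamma+(2i\xi)^{-1}\Delta_Y .
\]
The result is $-2ir^{-3}e^{-i(2n+1)\theta}\big(xL_n''+(1-x)L_n'+nL_n\big)$ at $x=\xi\rho$, and this vanishes. Thus $\cP e_n(\xi)=0$.

\textbf{Step 2: the main term.}
Take $\beta_0\in C_c^\infty(-1,1)$ with integral $1$. Put $\beta(\xi)=\kappa^{-1}\beta_0((\xi-1)/\kappa)$ and
\[
\chi_+=\int\beta(\xi)e_1(\xi)\,d\xi,\qquad\chi_1=2\re(m\chi_+).
\]
The modes decay like Gaussians in $Y$, and integration by parts in $\xi$ gives rapid decay in $\kappa Z$. Hence $\partial_Z^{-2}\chi_+\in\cS$ and $(\partial_Z-i)\chi_+\in\kappa\cS$. It follows that $\partial_Z|\chi_+|^2\in\kappa\cS$, and therefore
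\begin{equation}\label{quad}
\chi_1\partial_Z\chi_1-\re\big(m^2\partial_Z\chi_+^2\big)\in\kappa\cS .
\end{equation}

\textbf{Step 3: the second harmonic.}
With $\xi=\xi_1+\xi_2$,
\[
L_1(\xi_1\rho)L_1(\xi_2\rho)=\tfrac12L_0(\xi\rho)+\tfrac12L_2(\xi\rho)-\tfrac14(\xi_1-\xi_2)^2\rho^2 .
\]
Since $|\xi_1-\xi_2|\le2\kappa$ on the support of $\beta(\xi_1)\beta(\xi_2)$, we have, modulo $\kappa^2\cS$,
\[
\partial_Z\chi_+^2=\iint\beta(\xi_1)\beta(\xi_2)\,\frac{i\xi}2\big(G_5'\,e_0(\xi)+G_1'\,e_2(\xi)\big)\,d\xi_1d\xi_2 .
\]
By \eqref{G}, the coefficients are time derivatives of bounded functions. We absorb them into the unknown by setting $\chi=\chi_1+\Omega^{-1}\chi_2$, where
\[
\chi_2=-\re\Big(m^2\iint\beta(\xi_1)\beta(\xi_2)\,\frac{i\xi}2\big(G_5\,e_0(\xi)+G_1\,e_2(\xi)\big)\,d\xi_1d\xi_2\Big).
\]
Then $\partial_Z^{-2}\chi_2\in\cS$. Step 1 and \eqref{quad} give $\cP\chi_1=0$ and $\cP\chi_2+\chi_1\partial_Z\chi_1\in\kappa\cS$. The other terms in \eqref{pr1} lie in $\Omega^{-1}\cS\subset\kappa\cS$. Finally, $e_1(\xi)=G_3'e^{i\xi Z}$ at $Y=0$, which gives \eqref{pr2}.
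\end{proof}

\subsection{The approximate solution}
We take $m=\frac94iM$ in Lemma \ref{prof}, and define
\[
\Phi=\frac2{b_1}\lambda^{-3}\partial_Z^{-2}\chi,\qquad\Up=\nabla\Phi,\qquad\Ua=\bar U+\Up .
\]
Then
\begin{equation}\label{Up}
\partial_1\Up^1=\frac2{b_1\lambda}\chi,\qquad\partial_1^2\Up^1=\frac2{b_1}\partial_Z\chi .
\end{equation}
Every other component of $\nabla\Up$ and $\nabla^2\Up$ contains a $y$ derivative of $\Phi$. These components lie in $\lambda^{-1}\vartheta\cS$ and $\vartheta\cS$, respectively. With Lemma \ref{back}, we get for $k\ge0$
\begin{equation}\label{Uab}
|\nabla^{k+1}\Ua|\lesssim a\lambda^k,\qquad|\nabla^{k+1}\partial\Ua|\lesssim\lambda^k .
\end{equation}

We write $\cE$ for any function on $[0,1]\times\R^3$ such that, for every $k\ge0$,
\[
|\nabla^k\cE|\le C_k(t)\,\lambda^{k-1}\kappa\,\langle\kappa Z\rangle\langle Y\rangle^{n_0},\qquad\|C_k\|_{L^2(0,1)}\lesssim1 .
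\]

\begin{lemma}\label{speed}
For $i=1,2,3$,
\[
N^{11}_{i1}(\nabla\Ua)=\delta_{i1}\lambda^{-1}\big(\Omega q|Y|^2+2\chi\big)+\cE .
\]
\end{lemma}
\begin{proof}
We use \eqref{small} throughout. By \eqref{Uab}, the nonlinear part of $N$ has $k$th derivatives $O(a^2\lambda^k)$, so it is $\cE$. In the linear part, which is given by Lemma \ref{coef}, we insert $\Ua=\Us+\bar R+\Up$. The term $\bar R$ contributes $\cE$, by Lemma \ref{back}. The term $\Up$ contributes $2\delta_{i1}\lambda^{-1}\chi+\cE$, by \eqref{Up}.

By $\dv\Us=0$, \eqref{sh1} and \eqref{sh2}, the contribution of $\Us$ differs from $2\delta_{i1}V(t,y)$ by
\[
O\big(a\mu|z|+a\Omega/\mu\big)=O\big(\lambda^{-1}\kappa\langle\kappa Z\rangle\big).
\]
Since $\mu y=\lambda^{-\delta}Y$ and $n_0\delta\ge1$,
\[
2V=\lambda^{-1}\Omega q|Y|^2+O\big(a\lambda^{-1}|Y|^{n_0}\big).
\]
For $k\ge1$, the $k$th derivatives of these two errors are $O(a\mu^k\langle Y\rangle)$, and $a\mu^k\le\lambda^{k-1}\kappa$. So both errors are $\cE$.
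\end{proof}

\begin{lemma}\label{exact}
For large $\lambda$, the solution $U=\Ua+R$ with data $\Ua[0]$ is smooth on $[0,1]$. Moreover $\|\nabla U\|_{L^\infty_{t,x}}\to0$ and
\begin{equation}\label{R}
\lambda\|\nabla R\|_{L^2_tL^\infty_x}+\|\nabla^2R\|_{L^2_tL^\infty_x}\lesssim\lambda^{-3\delta}.
\end{equation}
\end{lemma}
\begin{proof}
Since $\bar U$ is an exact solution, $f=\cL_{\Ua}\Ua$ equals
\[
L\Up-N(\nabla\Ua)\nabla^2\Up-\big(N(\nabla\Ua)-N(\nabla\bar U)\big)\nabla^2\bar U .
\]
We call a term negligible if it is a finite sum of products $\cE\cdot\cS$. The last term is negligible, because $\nabla\Up\in\lambda^{-1}\cS$ and $a\mu\le\kappa$. In the middle term, the components of $\nabla^2\Up$ other than $\partial_1^2\Up^1$ give negligible terms, because $a\vartheta\le\kappa/\lambda$.

In the coordinates $(t,z,y)$,
\[
L\Up=\nabla\big(\partial_t^2-2\partial_t\partial_z-\Delta_y\big)\Phi .
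\]
The $y$ components of this field, and the term $\partial_z\partial_t^2\Phi$, lie in $\lambda^{-1}\Omega\vartheta\cS$. They are negligible, since $\Omega\vartheta\le\lambda a\vartheta\le\kappa$. By \eqref{Up} and Lemma \ref{speed}, what remains of $f$ is
\[
-\frac4{b_1\lambda}\big(\Omega\cP\chi+\chi\partial_Z\chi,\ 0,\ 0\big),
\]
up to negligible terms. This is negligible by \eqref{pr1}.

By \eqref{vol} and \eqref{Uab}, we can apply Theorem \ref{stab} with
\[
\Lambda=\lambda,\qquad\varrho=\lambda^{-2}\kappa^{\frac12}\Omega^{-\frac12},\qquad\Theta\lesssim\lambda a=\lambda^{2\delta}\Omega .
\]
Indeed, $\lambda^{2+\delta}\Theta^{1/2}\varrho\lesssim\lambda^{2\delta}\kappa^{1/2}=\lambda^{-3\delta}$. The conclusions follow from \eqref{st1} and \eqref{st2}.
\end{proof}

\subsection{The proof of Proposition \ref{blue}}
The solution $U$ of Lemma \ref{exact} is axisymmetric. Its data satisfy $\QQ U[0]=\Up[0]$ and $\PP U[0]=\Us[0]$. We have $\Up\in\lambda^{-2}\cS$ and $\partial_t\Up\in\lambda^{-1}\cS$. So \eqref{vol} and \eqref{sh1} give
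\[
\|\Up[0]\|_s\lesssim\lambda^{s-3-\frac\sigma2+5\delta},\qquad\|\Us[0]\|_{s'}\lesssim a\mu^{s'-2}\le\lambda^{\frac{s'(1+\sigma)}2-2+2\delta}.
\]
Both tend to zero by \eqref{del}.

It remains to compute $B$. On the axis, $v^2=1+N^{11}_{11}(\nabla U)$, and $v\to1$ uniformly. We combine Lemma \ref{speed}, \eqref{R} and \eqref{pr2}. For $|Z|\le1$ this gives
\begin{equation}\label{v}
\begin{aligned}
\lambda(v-1)&=2\re\big(mG_3'(\Omega t)e^{iZ}\big)+o(1),\\
\partial_1v&=2\re\big(imG_3'(\Omega t)e^{iZ}\big)+o(1),
\end{aligned}
\end{equation}
where the errors tend to zero in $L^2_tL^\infty_Z$.

Put $Z(t)=\lambda(x_1(t)-t)$ on the central ray, so that $\dot Z=\lambda(v-1)$ and $Z(0)=0$. As long as $|Z|\le1$, the norm $\|\dot Z\|_{L^1}$ is bounded. By \eqref{G} and an integration by parts,
\begin{equation}\label{avg}
\int_0^t\big(G_3'(\Omega t')-\tfrac29\big)e^{iZ(t')}\,dt'=O(\Omega^{-1}).
\end{equation}
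Since $\frac49m=iM$, the first line of \eqref{v} gives
\[
Z(t)=-M\int_0^t\sin Z(t')\,dt'+o(1).
\]
By Gronwall's inequality and continuity, $Z\to0$ uniformly on $[0,1]$. The second line of \eqref{v} and \eqref{avg} now give
\[
\log B=-\int_0^1\partial_1v(t,x_1(t))\,dt=M\int_0^1\cos Z(t)\,dt+o(1)\to M .
\]
This proves Proposition \ref{blue}, and with it Theorem \ref{ill}.\qed

\section{Strichartz estimates for solutions}
We return to Hadamard materials.

\begin{proposition}\label{str}
Let $U$ be a smooth solution on $[0,T]$, $T\le1$, with $\|K\|_{L^2(0,T)}\le1$ and with $F$ in a fixed compact subset of $\{\det F>0\}$. Let $w$ have spatial frequencies $|\xi|\simeq\nu\ge1$. For every $\delta>0$,
\[\|\nabla w\|_{L^2_tL^\infty_x}\lesssim\nu^{\frac76+\delta}\mathcal N,\qquad\mathcal N:=\|\partial w\|_{L^\infty_tL^2_x}+\|\cL_Uw\|_{L^2_tL^2_x}.
\]
\end{proposition}
\begin{proof}
Let $P$ be a smooth cutoff to frequencies $\simeq\nu$ with $Pw=w$.

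\textbf{Step 1: absorbing the time derivative.}
The kernel bound for commutators gives
\[
\|[P\partial_k,g^{kl}]\partial_lD\|_{L^2}\lesssim K\|\nabla D\|_{L^2}\lesssim K(\nu+K)\mathcal N .
\]
Therefore Lemma \ref{ww} implies
\begin{gather*}
(\partial_t^2-g^{kl}\partial_k\partial_l)PD=\partial_tPG+\mathcal B,\\
\|G\|_{L^2_tL^2_x}\lesssim\mathcal N,\qquad\|\mathcal B\|_{L^1_tL^2_x}\lesssim\nu\mathcal N .
\end{gather*}
This is the form of source used in \cite{AZ}. Define $D_1$ by $\partial_tD_1+\nu D_1=PG$ and $D_1(0)=0$. Young's inequality in time gives
\[
\|D_1\|_{L^\infty_tL^2_x}+\nu\|D_1\|_{L^2_tL^2_x}+\|\partial_tD_1\|_{L^2_tL^2_x}\lesssim\mathcal N .
\]
By Bernstein's inequality, $\|D_1\|_{L^2_tL^\infty_x}\lesssim\nu^{1/2}\mathcal N$. The modified unknown $\tilde D=PD-D_1$ has frequencies $\simeq\nu$, and satisfies
\begin{gather*}
\partial_t\tilde D=P(\partial_tD-G)+\nu D_1,\\
(\partial_t^2-g^{kl}\partial_k\partial_l)\tilde D=\mathcal B+\nu\partial_tD_1+g^{kl}\partial_k\partial_lD_1 .
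\end{gather*}
Using the last assertion of Lemma \ref{ww}, we conclude that
\begin{equation}\label{Dt}
\|\partial\tilde D\|_{L^\infty_tL^2_x}+\|(\partial_t^2-g^{kl}\partial_k\partial_l)\tilde D\|_{L^1_tL^2_x}\lesssim\nu\mathcal N .
\end{equation}

\textbf{Step 2: the scalar estimate.}
This step follows \cite{T3}. Extend $g$ to be constant in time outside $[0,T]$, and let $\tilde g$ be its space-time mollification at the scale $\nu^{-2/3}$. Since $\|\partial g\|_{L^1_tL^\infty_x}\lesssim1$,
\[
\|\partial\tilde g\|_{L^1_tL^\infty_x}\lesssim1,\qquad\|\partial^2\tilde g\|_{L^1_tL^\infty_x}\lesssim\nu^{\frac23},\qquad\|g-\tilde g\|_{L^1_tL^\infty_x}\lesssim\nu^{-\frac23}.
\]
By \eqref{Dt}, the function $\tilde f=(\partial_t^2-\tilde g^{kl}\partial_k\partial_l)\tilde D$ is $O(\nu^{4/3}\mathcal N)$ in $L^1_tL^2_x$. We split $[0,T]$ into $O(\nu^{1/3})$ intervals $I$ such that
\[
|I|\le\nu^{-\frac13},\qquad\|\partial^2\tilde g\|_{L^1(I;L^\infty)}\le\nu^{\frac13},\qquad\|\tilde f\|_{L^1(I;L^2)}\le\nu\mathcal N .
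\]
Lemma \ref{tat} and Bernstein's inequality give $\|\tilde D\|_{L^p(I;L^\infty)}\lesssim\nu^{\frac32-\frac1p}\mathcal N$. Summing over the intervals costs $\nu^{\frac1{3p}}$. The same two steps apply to $\omega_{ij}$, with $g^{kl}=c^2\delta^{kl}$. Taking $p$ close to $2$, we obtain
\begin{equation}\label{Dom}
\|PD\|_{L^2_tL^\infty_x}+\|P\omega\|_{L^2_tL^\infty_x}\lesssim\nu^{\frac76+\delta}\mathcal N .
\end{equation}

\textbf{Step 3: recovering $\nabla w$.}
Fix $(t,x_0)$. Define $D^0$ and $\omega^0$ like $D$ and $\omega$, but with the constant invertible matrix $E(t,x_0)$. For $\zeta_i=E_i^k(t,x_0)\xi_k$,
\[
|\zeta|^2\hat w^j=\zeta_j(\zeta_i\hat w^i)+\zeta_i(\zeta_i\hat w^j-\zeta_j\hat w^i).
\]
Hence $\nabla w=\mathcal K*P(D^0,\omega^0)$, with a kernel satisfying $\int(1+\nu|x|)|\mathcal K|\,dx\lesssim1$ uniformly in $(t,x_0)$. The kernel of $P$ obeys the same bound, and $|D-D^0|+|\omega-\omega^0|\lesssim K|x-x_0||\nabla w|$. Evaluating at $x_0$, we get
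\[
\|\nabla w\|_{L^\infty}\lesssim\|PD\|_{L^\infty}+\|P\omega\|_{L^\infty}+\nu^{-1}K\|\nabla w\|_{L^\infty}.
\]
The last term is $O(\nu^{1/2}K\mathcal N)$ by Bernstein's inequality. With \eqref{Dom}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth} by Proposition \ref{str}]
Let the smooth solution exist on $[0,t_1]$, with $t_1\le T$ and $\|K\|_{L^2(0,t_1)}\le1$. Then $|F(t)-F(0)|\le T^{1/2}$. So, for small $T$, the matrix $F$ stays in a compact subset of $\{\det F\ge J_0/2\}$ that depends only on $M_0$ and $J_0$.

For $w=\Delta_j\partial U$, the estimates \eqref{para} and \eqref{high} give $\mathcal N\lesssim2^{-(s-2)j}M_0$. Fix $\delta<s-\frac{19}6$. Bernstein's inequality and Proposition \ref{str} yield
\[
\|K\|_{L^2(0,t_1)}\lesssim M_0\sum_j2^{-(s-2)j}\min\big\{T^{\frac12}2^{\frac32j},\ 2^{(\frac76+\delta)j}\big\}.
\]
The sum tends to zero with $T$, by dominated convergence. So for a suitable $T=T(M_0,J_0)$ we have $\|K\|_{L^2(0,t_1)}\le\frac12$. By \eqref{high}, all Sobolev norms stay bounded. A continuity argument now extends the solution, with these bounds, to $[0,T]$.
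\end{proof}

\end{document}
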